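\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notations}{Notations and conventions}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\mm}{/\!\!/}
\newcommand{\thh}{T\kern-1pt H\kern-1pt H}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}
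\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fil}{\operatorname{fil}}
\newcommand{\holim}{\operatornamewithlimits{holim}}

\begin{document}
\title[Finite $BP\langle n+1\rangle$-complexes in algebraic $K$-theory]
{Algebraic $K$-theory of Morava $K$-theory\\ as a finite
$BP\langle n+1\rangle$-complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D55, 55N22, 55P42}

\begin{abstract}
For an odd prime $p$ and any height $n$, we show that the $p$-completed
algebraic $K$-theories of Morava $K$-theory $K(n)$ and of $\BP{n}_p$ are built
from finitely many suspensions of $\BP{n+1}_p$. For the topological cyclic
homology of $k(n)$ and $\BP{n}$ we give a resolution of length $n+2$ and
determine its terms. On the way, we prove that the Hahn--Wilson conjecture,
which is false in general, holds for every spectrum with a motivic filtration
that is finite modulo $(p,v_1,\dots,v_m)$.
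\end{abstract}
\maketitle

\section{Introduction}

Quillen~\cite{Qu72} described the algebraic $K$-theory of a finite field as
the fiber of an operation in topological $K$-theory. B\"okstedt and
Madsen~\cite{BM94} built $K(\Z_p)_p$, for $p$ odd, from finitely many copies of
the Adams summand $\ell_p=\BP{1}_p$. In this paper we prove a statement of the
same kind at every chromatic height, for the Morava $K$-theories and the
truncated Brown--Peterson spectra.

Let $G$ be a spectrum. A \emph{finite $G$-complex} is a spectrum obtained from
the suspensions $\Sigma^iG$, $i\in\Z$, by finitely many cofiber sequences. A
\emph{resolution} $F^a\to F^{a+1}\to\dots\to F^b$ of a spectrum $X$ is a tower
\[
0=X_{b+1}\to X_b\to\dots\to X_{a+1}\to X_a=X
\]
in which $X_{s+1}\to X_s$ has cofiber $\Sigma^{-s}F^s$. The maps
$F^s\to F^{s+1}$ are the connecting maps. Our main result combines
Theorems~\ref{thm:tc} and~\ref{thm:k} below.

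\begin{theorem}\label{thm:main}
Let $p$ be an odd prime and let $G=\BP{n+1}_p$. Give $k(n)$, for $n\ge1$, and
$\BP{n}$, for $n\ge0$, any $E_1$-$MU$-algebra structures.
\begin{itemize}
\item[(a)] $TC(k(n))_p$ has a resolution $F^{-n}\to\dots\to F^2$ by wedges of
even suspensions of $G$, with $2^{n+2}+2^n(p^{n+1}-p^n)$ summands in all.
\item[(b)] $TC(\BP{n})_p$ has a resolution $G=F^0\to\dots\to F^{n+2}$ by wedges
of even suspensions of $G$, with $2^{n+2}+2^n(n+1)(p-1)$ summands in all.
\item[(c)] $K(k(n))_p$, $K(K(n))_p$ and $K(\BP{n}_p)_p$ are finite
$G$-complexes.
\end{itemize}
In \textup{(a)} and \textup{(b)}, $F^s$ has one summand $\Sigma^qG$ for each
basis element of bidegree $(s,q)$ listed in Theorem~\ref{thm:input}.
\end{theorem}

For example, let $n=1$ and $G=\BP{2}_p$, and put
$U=\bigvee_{i=p}^{p^2-1}\Sigma^{2i}G$ and
$U'=G\vee\Sigma^{2p^2+2p-2}G\vee U$. Then $TC(\ell/p)_p$ has a resolution
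\begin{equation}\label{eq:example}
\Sigma^{2p-2}G\longrightarrow\Sigma^{2p-2}G\vee U'\longrightarrow
\Sigma^{2p^2}G\vee U'\longrightarrow\Sigma^{2p^2}G\,.
\end{equation}
Ausoni and Rognes~\cite{AR12} showed for $p\ge5$ that $V(1)_*TC(\ell/p)$ is a
free $P(v_2)$-module of rank $2p^2-2p+8$. In~\eqref{eq:example} each of their
generators has become a copy of $\BP{2}_p$ in a resolution of the spectrum
itself. In the same way, the $4p+4$ generators of $V(1)_*TC(\ell)$ found
in~\cite{AR02} index a resolution of $TC(\ell)_p$.

The first map in the tower of part~(b) has the following consequence.

\begin{corollary}\label{cor:unit}
For $p$ odd and $n\ge0$, the unit $S\to\BP{n+1}_p$ extends to a map of spectra
$K(\BP{n})\to\BP{n+1}_p$. Likewise, the unit of $\BP{2}_p$ extends to a map
$K(ku)\to\BP{2}_p$.
\end{corollary}

The maps to Lubin--Tate spectra given by the chromatic
Nullstellensatz~\cite{BSY} are multiplicative, but their targets are periodic
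and have algebraically closed residue fields. We do not claim that our maps are
multiplicative.

The redshift program of Ausoni and Rognes predicts that the algebraic
$K$-theory of a ring spectrum of height $n$ resembles a spectrum of height
$n+1$. So far the resemblance has been measured with finite coefficients.
Following Mahowald and Rezk~\cite{MR99}, a bounded below $p$-complete spectrum
has fp-type at most $m$ if its smash product with a finite complex of type
$m+1$ has finite total homotopy. Hahn and Wilson~\cite{HW22} proved that
$K(\BP{n}_p)_p$ has fp-type $n+1$, for $E_3$ forms of $\BP{n}$. Using the
motivic filtration of Hahn, Raksit and Wilson~\cite{HRW}, the syntomic
cohomology modulo $(p,v_1,\dots,v_{n+1})$ was computed for $k(n)$ by
Angelini-Knoll, Hahn and Wilson~\cite{AKHW}, and for $\BP{n}$ by
Angelini-Knoll~\cite{AK26}. The integral $K$-groups of $k(n)$ are studied
in~\cite{AKB26}. Determining the spectra $K(\BP{n})$ and $K(K(n))$ is posed as
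a main open problem in~\cite{HW22} and~\cite{AKHW}.

Hahn and Wilson conjectured that every spectrum of fp-type at most $m$ lies in
the thick subcategory generated by $\BP{m}_p$. Lee and Levy~\cite{LL24} proved
this for $m=1$, and proved its $K(m)$-local analogue for all $m$. However, a
recent preprint~\cite{OAI26} gives counterexamples for $m=2$ at all large
primes. Thus Theorem~\ref{thm:main}(c) is not a formal consequence of the known
finiteness results, already for $K(\ell_p)$. We deduce it from the following
replacement for the conjecture, which is proved as Theorems~\ref{thm:res}
and~\ref{thm:finite}.

\begin{theorem}\label{thm:crit}
Let $p$ be odd and $m\ge1$. Let $X$ be a complete filtered module over the even
filtration of the sphere, such that $\gr^wX$ is $p$-complete for all $w$ and
zero for $w\ll0$. Suppose that the bigraded homotopy $T(X)$ of
$\gr X/(p,v_1,\dots,v_m)$ is finite.
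\begin{itemize}
\item[(a)] The underlying spectrum $|X|$ is a finite $\BP{m}_p$-complex.
\item[(b)] If $T(X)$ lies in internal degrees $0\le q<2p^{m+1}/(p-1)$, then
$|X|$ has a resolution in which $F^s$ has one summand $\Sigma^q\BP{m}_p$ for
each basis element of $T^{s,q}(X)$.
\end{itemize}
\end{theorem}

The difficulty is to construct maps to $\BP{m}_p$. The obstructions are
multiples of the Milnor primitives $Q_j$, $j>m$, by monomials in
$v_0,\dots,v_m$, and on the first page of the relevant spectral sequence they
occur in arbitrarily low degrees. We show that they cancel in a range just
wide enough to contain the syntomic cohomology of $k(n)$ and $\BP{n}$. The idea
of controlling maps to $\BP{m}$ by such a cancellation is due to Angeltveit and
Lind~\cite{AL17}, and Lee~\cite{Lee24} proved a vanishing line for the odd
classes in the Adams spectral sequence for endomorphisms of $\BP{m}$. Our
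Proposition~\ref{prop:van} is a statement of the same kind, and we prove it
directly. Part~(a) is reduced to part~(b) by a truncation, as in the theory of
Castelnuovo--Mumford regularity.

Our method does not identify the operations $F^s\to F^{s+1}$ explicitly, and we
make no claim at $p=2$.

\medskip

The paper is organized as follows. Section~\ref{sec:fil} fixes our notation for
filtered modules and comodules. Section~\ref{sec:van} establishes the vanishing
range, by a calculation in the dual Steenrod algebra. In Section~\ref{sec:coh}
we describe the mod~$p$ cohomology of the objects to be resolved, and in
Section~\ref{sec:res} we construct the resolutions. Section~\ref{sec:tc}
contains the applications to $TC$ and algebraic $K$-theory.

\begin{notations}
Throughout, $p$ is an odd prime and $m\ge1$. We denote $p$-completion by $X_p$,
and polynomial and exterior algebras over $\F_p$ by $P(-)$ and $E(-)$. The
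spectrum $MU$ is localized at $p$. We use the Hazewinkel generators $v_i$, with
$v_0=p$ and $|v_i|=2p^i-2$. We put
\[
G=\BP{m}_p\,,\qquad R=\pi_*G=\Z_p[v_1,\dots,v_m]\,,\qquad
\fm=(p,v_1,\dots,v_m)\subset R\,,
\]
and regard $G$ as an $MU$-module. Finally, we set $c=2p^{m+1}/(p-1)$. Since
$p\ge3$,
\begin{equation}\label{eq:c}
\sum_{i=1}^m2p^i\;<\;c\;\le\;2p^m(p-1)=|v_{m+1}|-|v_m|\,.
\end{equation}
\end{notations}

\section{Filtered modules}\label{sec:fil}

A filtered spectrum $X$ is a tower $\dots\to X^{w+1}\to X^w\to\cdots$. We write
$|X|$ for its colimit and $\gr^wX=X^w/X^{w+1}$, and call $w$ the weight. The
tower is \emph{complete} if its limit is zero. The even filtration of the
$p$-local sphere is the filtered $E_\infty$-ring
\[
S_{ev}=\Tot\,\tau_{\ge2*}(MU^{\wedge\bullet+1})\,.
\]
It is constant in weights $\le0$. By a \emph{filtered module} we mean an
$S_{ev}$-module. Let $\cO=\gr S_{ev}$, and let $\cD$ be the $\infty$-category of
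$\cO$-modules in graded spectra. Objects of $\cD$ may be viewed as filtered
modules with zero structure maps, and $\gr$ is left adjoint to this functor.

For a filtered or graded object $X$, an integer $s$ and an even integer $q$,
define
\[
X[s,q]^w=\Sigma^{q-s}X^{w-q/2}\qquad\text{and}\qquad
\pi^{s,q}(X)=\pi_{q-s}X^{q/2}\,.
\]
We call $s$ the cohomological degree and $q$ the internal degree. Note that
$\Sigma X=X[-1,0]$. For $Y,Z\in\cD$ let $\Ext^{s,q}(Y,Z)$ be the group of
homotopy classes of maps $Y\to Z[-s,q]$.

We use the following standard facts, for which we refer
to~\cite{GIKR,GWX,Ps23,HRW}.

\smallskip\noindent
\textbf{Comodules.} The symmetric monoidal $\infty$-category $\cD$ is Hovey's
stable category of even $MU_*MU$-comodules, and $\cO$ corresponds to $MU_*$.
The invariant ideal $I=(p,v_1,\dots,v_m)$ gives commutative algebras
$\cO_a=MU_*/I^a$ in $\cD$, for $a\ge1$. Their homotopy lies in weights $\ge0$,
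and the weight zero part of $\cO_1$ is $H\F_p$.

\smallskip\noindent
\textbf{Extended comodules.} The functor $\Phi N=MU_*MU\otimes_{MU_*}N$ extends
to a right adjoint from the derived category of even $MU_*$-modules to $\cD$.
It satisfies $\Phi N\otimes\cO_a\simeq\Phi(N\otimes^{\mathbb L}MU_*/I^a)$. For
a discrete $N$, the homotopy of $\Phi N$ is $N$, in cohomological degree zero.
If $M$ is an $MU$-module with even homotopy, then $\tau_{\ge2*}M$ is a complete
filtered module with colimit $M$ and associated graded $\Phi(\pi_*M)$.

\smallskip\noindent
\textbf{Cohomology.} Let $\bH=\Phi\F_p$ and $H^{s,q}(Y)=\Ext^{s,q}(Y,\bH)$.
Then $A=H^{*,*}(\bH)$ is the mod~$p$ Steenrod algebra, bigraded so that $P^i$
has bidegree $(0,2i(p-1))$ and $Q_i$ has bidegree $(1,|v_i|)$. Let
$E[m]=E(Q_0,\dots,Q_m)$. The map $\Phi R\to\bH$ identifies $H^{*,*}(\Phi R)$
with $A\mm E[m]=A\otimes_{E[m]}\F_p$. The extension
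\begin{equation}\label{eq:kinv}
\bigoplus_{i=0}^m\bH[0,|v_i|]\longrightarrow\Phi(R/\fm^2)\longrightarrow\bH
\end{equation}
is classified by $(Q_0,\dots,Q_m)$, up to units that we suppress. For $i\ge1$
this expresses that $Q_i$ is the first $k$-invariant of $k(i)$.

\smallskip
For $Y\in\cD$ we put
\[
T^{s,q}(Y)=\pi^{s,q}(Y\otimes\cO_1)\,,
\]
and for a filtered module $X$ we write $T(X)=T(\gr X)$. Since
$\Phi R\otimes\cO_a=\Phi(R/\fm^a)$, the group $T(\Phi R)$ is $\F_p$, in bidegree
$(0,0)$.

\begin{definition}
A filtered module $X$ is \emph{admissible} if it is complete, $\gr^wX$ is
$p$-complete for all $w$ and zero for $w\ll0$, and $T(X)$ is finite. A bigraded
$\F_p$-vector space is \emph{narrow} if it is finite and lies in internal
degrees $0\le q<c$.
\end{definition}

Admissible modules are closed under shifts and fibers. The module
$\widetilde G=\tau_{\ge2*}G$ is admissible, and
$|\widetilde G[s,q]|=\Sigma^{q-s}G$.

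\begin{lemma}\label{lem:nak}
Let $X$ be admissible. Each $\gr^wX$ is a finite wedge of suspensions of
$H\Z_p$ and of spectra $H\Z/p^r$. If $T(X)=0$, then $X=0$.
\end{lemma}

\begin{proof}
Let $Y_j=\gr X\otimes MU_*/(p,\dots,v_{j-1})$. For $1\le j\le m$ there are
cofiber sequences
\begin{equation}\label{eq:koszul}
Y_j[0,|v_j|]\xrightarrow{\ v_j\ }Y_j\longrightarrow Y_{j+1}\,.
\end{equation}
Each $Y_j$ vanishes in low weights, and $v_j$ raises the weight. By induction
on the weight, if $Y_{j+1}$ has finite total homotopy in each weight, or is
zero, then the same holds for $Y_j$. Hence $\gr^wX/p$ has finite total
homotopy, and vanishes if $T(X)=0$. Both claims follow, since $\gr^wX$ is a
$p$-complete module over $\gr^0S_{ev}=H\Z_{(p)}$ and $X$ is complete.
\end{proof}

\section{A vanishing range}\label{sec:van}

For a bigraded $A$-module $N$, let $h^{s,q}(N)$ be the cohomology of the
complex
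\[
N\otimes P(v_0,\dots,v_m)\,,\qquad d=\sum_{i=0}^m v_iQ_i\,.
\]
Here $v_i$ is a formal variable of bidegree $(0,-|v_i|)$, so $d$ has bidegree
$(1,0)$. Short exact sequences of modules induce long exact sequences in $h$.
Let $A(m)\subset A$ be the finite subalgebra generated by $Q_0$ and
$P^1,\dots,P^{p^{m-1}}$. It contains $E[m]$ as a normal subalgebra.

\begin{proposition}\label{prop:van}
We have $h^{s,q}(A\mm A(m))=0$ for $s>0$ and $q\le c$.
\end{proposition}

We prepare for the proof. By~\cite{Mi58}, the dual of $A\mm E[m]$ is
\[
J=P(\bar\xi_r\mid r\ge1)\otimes E(\bar\tau_j\mid j>m)\,,
\]
with $\bar\xi_r$ in bidegree $(0,2p^r-2)$ and $\bar\tau_j$ in bidegree
$(1,2p^j-2)$. For $0\le i\le m$ the operation $Q_i$ acts, up to sign, as the
derivation with
\[
Q_i\bar\xi_r=0\qquad\text{and}\qquad Q_i\bar\tau_j=\bar\xi_{j-i}^{\,p^i}\,.
\]
The dual of $A\mm A(m)$ is spanned by the monomials in which the exponent of
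$\bar\xi_r$ is divisible by $p^{m+1-r}$ for each $r\le m$. Both this span and
the span of the remaining monomials are preserved by $Q_0,\dots,Q_m$. Hence
$A\mm A(m)$ is an $E[m]$-module summand of $A\mm E[m]$, and it suffices to
prove the vanishing for the latter.

Define the \emph{size} of a monomial additively, by giving $\bar\xi_r$ size
$p^r$ and $\bar\tau_j$ size $p^j$. The $Q_i$ preserve size, so $J$ splits as a
sum of finite $E[m]$-modules $J_e$ of size $e$. If $e<p^{m+1}$, then $J_e$ lies
in cohomological degree zero. We therefore fix $e\ge p^{m+1}$. For
$0\le k\le m+1$ consider the complex
\[
C_k=\Hom(J_e,\F_p)\otimes P(v_k,\dots,v_m)\,,\qquad d=\sum_{i=k}^m v_iQ_i\,.
\]
Thus $C_{m+1}$ has zero differential, and $C_0$ is the summand of size $e$ in
the complex defining $h(A\mm E[m])$. Put
\[
N=\Bigl\lfloor\frac{e}{p^m(p-1)}\Bigr\rfloor\ge1\,.
\]

\begin{lemma}\label{lem:ann}
Let $s>0$. The group $H^s(C_m)$ is annihilated by $v_m$, and for $0\le k<m$ the
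group $H^s(C_k)$ is annihilated by $v_k^N$.
\end{lemma}

\begin{proof}
The complex $(J,Q_k)$ is the Koszul complex of the regular sequence
$\bar\xi_{j-k}^{\,p^k}$, $j>m$. It is therefore exact in positive degrees, and
each of its direct summands has a contraction in positive degrees. It follows
that $v_k$ annihilates the positive degree cohomology of
$\Hom(J_e,\F_p)\otimes P(v_k,\dots,v_m)$ for the differential $v_kQ_k$. This
settles the case $k=m$.

For $k<m$ we use a filtration that removes the other terms of $d$. Let $b_j=0$
for $j\le m$, and $b_j=p^{-m-1}+\dots+p^{-j}$ for $j>m$. Define an additive
function $\nu$ on monomials by
\[
\nu(\bar\xi_r)=p^r\,b_{r+k}\qquad\text{and}\qquad\nu(\bar\tau_j)=p^j\,b_j\,.
\]
For $j>m$ and $k\le i\le m$ we have $\nu(\bar\xi_{j-i}^{\,p^i})=p^jb_{j-i+k}$.
This equals $\nu(\bar\tau_j)$ when $i=k$, and is at most
$p^jb_{j-1}=\nu(\bar\tau_j)-1$ when $i>k$. Hence $\lfloor\nu\rfloor$ defines a
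finite filtration of $C_k$ by complexes of $P(v_k,\dots,v_m)$-modules, whose
associated graded has the differential $v_kQ_k$.

A monomial of positive cohomological degree contains some $\bar\tau_j$, so it
has $\nu\ge1$. Since $b_j<p^{-m}/(p-1)$, a monomial of size $e$ has
$\lfloor\nu\rfloor\le N$. Thus $H^s(C_k)$ has a filtration with at most $N$
nonzero quotients, each annihilated by $v_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:van}]
Let $s>0$. Every monomial of size $e$ has internal degree at least
$2e(p-1)/p$, so this is a lower bound for the internal degrees of
$H^s(C_{m+1})$. The short exact sequence
\[
0\to C_k\xrightarrow{\ v_k\ }C_k\to C_{k+1}\to0
\]
embeds $H^s(C_k)/v_k$ in $H^s(C_{k+1})$. By Lemma~\ref{lem:ann}, passing from
$C_{k+1}$ to $C_k$ lowers the bound by at most $(N-1)|v_k|$ when $k<m$, and does
not lower it when $k=m$. Now $\sum_{k<m}|v_k|<2p^m/(p-1)$. Hence $H^s(C_0)$ lies
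in internal degrees at least
\begin{align*}
\frac{2e(p-1)}p-(N-1)\frac{2p^m}{p-1}
&\ge2e\Bigl(\frac{p-1}p-\frac1{(p-1)^2}\Bigr)+\frac{2p^m}{p-1}\\
&\ge2p^m\Bigl(p-1-\frac1{(p-1)^2}\Bigr)\,.
\end{align*}
The second inequality uses that $e\ge p^{m+1}$ and that the coefficient of $e$
is positive. For $p\ge3$ we have
\[
p-1-\frac1{(p-1)^2}\;\ge\;\frac74\;>\;\frac32\;\ge\;\frac p{p-1}\,,
\]
so the last bound exceeds $c$.
\end{proof}

\section{The mod $p$ cohomology}\label{sec:coh}

In this section we show that when $T(Y)$ is narrow, $H^{*,*}(Y)$ is built from
the module treated in Proposition~\ref{prop:van}. To do so we construct the
desired resolution of $Y$ modulo $I^2$, where degree considerations suffice.

We extend our notation to $\cO_a$-modules $Z$ by setting
\[
\bar Z=Z\otimes_{\cO_a}\cO_1\,,\qquad T(Z)=\pi^{*,*}(\bar Z)\,,\qquad
H^{*,*}(Z)=\Ext_{\cO_a}(Z,\bH)=\Ext_{\cO_1}(\bar Z,\bH)\,.
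\]
For $Z=Y\otimes\cO_a$ this recovers $T(Y)$ and $H^{*,*}(Y)$. In particular,
taking $Y=\Phi R$ and $a=1$,
\begin{equation}\label{eq:A1}
\Ext_{\cO_1}(\bH,\bH)\cong A\mm E[m]\,.
\end{equation}
A class in $H^{-s,q}(Z)$ is a map $\bar Z\to\bH[s,q]$, so it induces a linear
functional on $T^{s,q}(Z)$.

\begin{lemma}\label{lem:first}
Let $Z$ be an object of $\cD$ or an $\cO_a$-module. Suppose that $T(Z)$ is
narrow and lies in cohomological degrees $\ge s_0$.
\begin{itemize}
\item[(a)] The groups $H^{s,q}(Z)$ are finite, and vanish when $s>-s_0$ and
$q<|v_{m+1}|$.
\item[(b)] Every linear functional on $T^{s_0,q}(Z)$ is induced by a class in
$H^{-s_0,q}(Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $Z$ is an $\cO_1$-module. Let $Z_{\ge q}$ be its submodule
in internal degrees $\ge q$. A module concentrated in one weight is just an
$H\F_p$-module. So $Z$ has a finite filtration with one quotient $\bH[s',q']$
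for each basis element of $T^{s',q'}(Z)$, where $s'\ge s_0$ and $q'\ge0$. In
positive cohomological degrees, the groups~\eqref{eq:A1} begin in internal
degree $|\bar\tau_{m+1}|=|v_{m+1}|$. This proves~(a).

For~(b) we may assume $q<c$. The functional is realized by a map
\[
Z_{\ge q}\to Z_{\ge q}/Z_{\ge q+2}\to\bH[s_0,q]\,.
\]
The obstruction to extending it over $Z$ lies in $H^{1-s_0,q}(Z/Z_{\ge q})$,
which vanishes by~(a).
\end{proof}

\begin{lemma}\label{lem:second}
Let $Z$ be an $\cO_2$-module with $T(Z)$ narrow. Then $Z$ has a finite
filtration $\dots\to Z_{s+1}\to Z_s\to\cdots$ in which $Z_s/Z_{s+1}$ is a sum of
one copy of $\Phi(R/\fm^2)[s,q]$ for each basis element of $T^{s,q}(Z)$.
\end{lemma}

\begin{proof}
We use induction on the dimension of $T(Z)$. If $T(Z)=0$, then $Z=0$, because
$I/I^2$ is an $\cO_1$-module. Otherwise, let $s_0$ be the lowest cohomological
degree of $T(Z)$. By Lemma~\ref{lem:first}(b), a dual basis of $T^{s_0,*}(Z)$ is
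induced by maps $Z\to\bH[s_0,q]$ with $q<c$.

The sequence~\eqref{eq:kinv} is one of $\cO_2$-modules. The obstructions to
lifting these maps to $\Phi(R/\fm^2)[s_0,q]$ lie in the groups
$H^{1-s_0,q+|v_i|}(Z)$ for $0\le i\le m$. They vanish by~\eqref{eq:c} and
Lemma~\ref{lem:first}(a). The lifts define a map to a sum of shifts of
$\Phi(R/\fm^2)$, and on $T$ this map is the projection onto $T^{s_0,*}(Z)$. The
inductive hypothesis applies to its fiber.
\end{proof}

\begin{proposition}\label{prop:coh}
Let $Y\in\cD$, and suppose that $T(Y)$ is narrow and lies in cohomological
degrees $\ge s_0$. Then the $A$-module $H^{*,*}(Y)$ has a finite filtration
whose quotients are copies of $A\mm A(m)$, with generators in bidegrees $(s,q)$
satisfying $s\le-s_0$ and $q\ge0$.
\end{proposition}

\begin{proof}
Let $A_2=\Ext_{\cO_2}(\bH,\bH)$. We first check that the ring map $A_2\to A$ is
surjective. Its image contains $Q_0,\dots,Q_m$ by~\eqref{eq:kinv}. It also
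contains the image of $\Ext_{\cO_1}(\bH,\bH)$, which maps onto $A\mm E[m]$
by~\eqref{eq:A1}. So the image is a right $E[m]$-submodule of $A$ that surjects
onto $A\otimes_{E[m]}\F_p$, and must be all of $A$.

Now apply $H^{*,*}$ to the filtration of $Z=Y\otimes\cO_2$ given by
Lemma~\ref{lem:second}. We obtain a spectral sequence of $A_2$-modules, with
finitely many nonzero columns
\[
E_1^s=A\mm E[m]\otimes T^{s,*}(Y)^\vee\Longrightarrow H^{*,*}(Y)\,.
\]
The dual of $T^{s,q}(Y)$ has bidegree $(-s,q)$, and the differentials
$d_r\colon E_r^s\to E_r^{s-r}$ have bidegree $(1,0)$. On the $E_1$-term and on
the abutment, $A_2$ acts through $A$. By surjectivity, the differentials are
$A$-linear and the filtration of the abutment is by $A$-submodules.

The differential $d_1$ is given by a matrix of elements of $A\mm E[m]$ of
internal degree less than $c$. In this range $A\mm E[m]$ agrees with its
submodule $A(m)\mm E[m]$. Indeed, the first class of positive degree in the dual
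of $A\mm A(m)$ is $\bar\xi_1^{\,p^m}$, of internal degree $2p^m(p-1)\ge c$. So
$(E_1,d_1)$ is induced from a complex of $A(m)$-modules with terms
$A(m)\mm E[m]\otimes T^{s,*}(Y)^\vee$. Since $A$ is free over $A(m)$,
\[
E_2^s=A\otimes_{A(m)}M_s\,,
\]
where $M_s$ is a finite $A(m)$-module in cohomological degree $-s$ and internal
degrees $\ge0$.

For $r\ge2$ the differential $d_r$ takes $M_s$ to cohomological degree $1-s$,
whereas $E_r^{s-r}$ lies in cohomological degrees $\ge r-s$. Hence
$E_2=E_\infty$. Finally, $M_s=0$ for $s<s_0$, and each $M_s$ has a composition
series with quotients $\F_p$. Inducing these up to $A$ gives the asserted
filtration.
\end{proof}

\section{Resolutions}\label{sec:res}

We now lift cohomology classes, first along the $\fm$-adic tower of $R$ and
then along the filtration of $\widetilde G$.

\begin{proposition}\label{prop:lift}
Let $Y\in\cD$, and suppose that $T(Y)$ is narrow and lies in cohomological
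degrees $\ge s_0$. For $q<c$, the group $\Ext^{s,q}(Y,\Phi R)$ vanishes when
$s>-s_0$, and the map
\[
\Ext^{-s_0,q}(Y,\Phi R)\to H^{-s_0,q}(Y)
\]
is surjective.
\end{proposition}

\begin{proof}
Since $R$ is $\fm$-adically complete in each degree, we have
$\Phi R\simeq\holim_a\Phi(R/\fm^a)$. This tower gives a spectral sequence
\[
E_1=H^{*,*}(Y)\otimes P(v_0,\dots,v_m)\Longrightarrow\Ext^{*,*}(Y,\Phi R)\,,
\]
filtered by polynomial degree, whose differentials have bidegree $(1,0)$. It
converges completely, because by Lemma~\ref{lem:first}(a) the $E_1$-term is
finite in each bidegree and polynomial degree. The spectral sequence is linear
over $P(v_0,\dots,v_m)$, so $d_1=\sum v_iQ_i$ by~\eqref{eq:kinv}. Thus
$E_2=h(H^{*,*}(Y))$.

By Propositions~\ref{prop:coh} and~\ref{prop:van}, the $E_2$-term vanishes in
bidegrees $(s,q)$ with $s>-s_0$ and $q<c$. This proves the first claim. If
$x\in H^{-s_0,q}(Y)$ with $q<c$, then $Q_ix=0$ for $0\le i\le m$,
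by~\eqref{eq:c} and Lemma~\ref{lem:first}(a). So $d_1x=0$, and all later
differentials on $x$ land in groups that vanish.
\end{proof}

\begin{theorem}\label{thm:res}
Let $X$ be an admissible filtered module with $T(X)$ narrow. Then $X$ has a
finite filtration $\dots\to X_{s+1}\to X_s\to\cdots$ by filtered modules, in
which $X_s/X_{s+1}$ is a sum of one copy of $\widetilde G[s,q]$ for each basis
element of $T^{s,q}(X)$. In particular, $|X|$ has a resolution with
\[
F^s=\bigvee_q\bigl(\Sigma^qG\bigr)^{\vee\dim T^{s,q}(X)}\,.
\]
If $s_0$ is the lowest cohomological degree of $T(X)$, then the map
$X\to X/X_{s_0+1}$ induces the projection of $T(X)$ onto $T^{s_0,*}(X)$.
\end{theorem}

\begin{proof}
We use induction on the dimension of $T(X)$, starting from
Lemma~\ref{lem:nak}. By Lemma~\ref{lem:first}(b) and
Proposition~\ref{prop:lift}, each functional on $T^{s_0,q}(X)$ is induced by a
map $\gr X\to\Phi R[s_0,q]$, or equivalently by a map of filtered modules
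$X\to\Phi R[s_0,q]$.

We claim that this map lifts to $\widetilde G[s_0,q]$. Let $\widetilde G_j$ be
the filtered module with $\widetilde G_j^w=\widetilde G^w/\widetilde G^{w+j}$.
Then $\widetilde G_1=\Phi R$, the fiber of
$\widetilde G_{j+1}\to\widetilde G_j$ is $\Phi R[-2j,-2j]$, and
$\widetilde G\simeq\holim_j\widetilde G_j$ by completeness. The obstruction to
lifting a map $X\to\widetilde G_j[s_0,q]$ by one more step lies in
\[
\Ext^{2j+1-s_0,\;q-2j}(\gr X,\Phi R)\,.
\]
This group is zero by Proposition~\ref{prop:lift}, which proves the claim.

Applying the claim to a dual basis of $T^{s_0,*}(X)$, we get a map from $X$ to
a sum of modules $\widetilde G[s_0,q]$ that induces the projection onto
$T^{s_0,*}(X)$. Its fiber $X_{s_0+1}$ is admissible, and $T(X_{s_0+1})$ is the
part of $T(X)$ in cohomological degrees $>s_0$. The inductive hypothesis
applies to it.
\end{proof}

The restriction on internal degrees can be removed, at the cost of losing
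control of the summands.

\begin{theorem}\label{thm:finite}
If $X$ is an admissible filtered module, then $|X|$ is a finite $G$-complex.
\end{theorem}

\begin{proof}
Choose $w_0$ such that $T^{*,q}(X)=0$ for $q\ge2w_0$, and define $X'$ by
$(X')^w=X^{\max(w,w_0)}$. This is a filtered module mapping to $X$, because
$S_{ev}$ is constant in weights $\le0$. It is complete. Its associated graded
agrees with $\gr X$ in weights $\ge w_0$ and vanishes in lower weights.

Let $\sigma=|v_1|+\dots+|v_m|$. By the cofiber sequences~\eqref{eq:koszul}, for
any $Y\in\cD$ the weight $w$ part of $Y\otimes\cO_1$ has a natural finite
filtration by suspensions of the spectra $Y^{w'}/p$ with
$w-\sigma/2\le w'\le w$. Hence $T^{*,q}(X')$ is zero for $q<2w_0$. It is finite
for each $q$ by Lemma~\ref{lem:nak}, and it equals $T^{*,q}(X)=0$ for
$q\ge2w_0+\sigma$.

Since $\sigma<c$ by~\eqref{eq:c}, the module $X'[0,-2w_0]$ is admissible with
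narrow $T$. By Theorem~\ref{thm:res}, the spectrum $|X'|=X^{w_0}$ is a finite
$G$-complex. The cofiber of $X^{w_0}\to|X|$ has a finite filtration with
quotients $\gr^wX$ for $w<w_0$. These are finite $G$-complexes by
Lemma~\ref{lem:nak}, since $H\Z_p\simeq G/(v_1,\dots,v_m)$.
\end{proof}

\begin{remark}
It follows that the counterexamples of~\cite{OAI26} do not underlie admissible
filtered modules for $m=2$. An fp-type condition bounds the abutment of the
motivic spectral sequence with finite coefficients, whereas admissibility bounds
its initial term.
\end{remark}

\section{Topological cyclic homology}\label{sec:tc}

Let $B$ be an $E_1$-$MU$-algebra form of $k(n)$ or of $\BP{n}$. We recall its
motivic filtration from \cite[App.~A]{HRW}, \cite{AKHW} and~\cite{AK26}. Put
\[
M^\bullet=\bigl(\thh(B)\wedge_{\thh(MU)}
MU^{\wedge_{\thh(MU)}\bullet+1}\bigr)_p\,.
\]
Each $M^i$ is a connective $MU$-module with circle action, and has even
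homotopy. One defines
\[
\fil TC^-(B)=\Tot\,\tau_{\ge2*}(M^\bullet)^{hS^1}\qquad\text{and}\qquad
\fil TP(B)=\Tot\,\tau_{\ge2*}(M^\bullet)^{tS^1}\,.
\]
The canonical map and the Frobenius refine to maps of filtered modules. Their
equalizer $\fil TC(B)$ is complete, has $p$-complete graded pieces, and has
colimit $TC(B)_p$. The bigraded group $T(\fil TC(B))$ is by definition the
syntomic cohomology of $B$ modulo $(p,v_1,\dots,v_m)$. The cohomological degree
is called the Adams weight in those references.

\begin{lemma}\label{lem:adm}
If $T(\fil TC(B))$ is finite, then $\fil TC(B)$ is admissible.
\end{lemma}

\begin{proof}
We must show that $Y=\gr\fil TC(B)$ vanishes in low weights. Call $Z\in\cD$
\emph{$I$-complete} if $Z\to\holim_aZ\otimes\cO_a$ is an equivalence. Since each
$\cO_a$ is dualizable, such objects are closed under limits. They include
$\Phi N$ for every derived $I$-complete $MU_*$-module $N$.

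The spectra $(M^i)^{hS^1}$ and $(M^i)^{tS^1}$ are the limits of the same
constructions on the Postnikov sections of $M^i$, see \cite[\S I.2]{NS18}. By
evenness these towers are surjective on homotopy groups. At each finite stage
the homotopy groups are derived $p$-complete and $v_1,\dots,v_m$ act
nilpotently. Hence $\pi_*(M^i)^{hS^1}$ and $\pi_*(M^i)^{tS^1}$ are derived
$I$-complete. Passing to totalizations and to the equalizer shows that $Y$ is
$I$-complete.

Each comodule $I^a/I^{a+1}$ has a finite filtration with quotients
$\cO_1[0,q]$, where $q\ge0$. So if $T(Y)$ vanishes in internal degrees $<q_0$,
then so does the homotopy of every $Y\otimes\cO_a$, and therefore that of $Y$.
\end{proof}

From now on we take $m=n+1$. We quote two computations. The classes in them have
the following bidegrees $(s,q)$:
\[
\|\partial\|=(1,0)\,,\quad\|\lambda_i\|=(1,2p^i)\,,\quad
\|\bar\epsilon_i\|=(-1,2p^i-2)\,,\quad\|t\|=(0,-2)\,.
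\]
For $\Lambda\subset\{1,\dots,n\}$ let
$\bar\epsilon_\Lambda=\prod_{i\in\Lambda}\bar\epsilon_i$ and
$f(\Lambda)=\sum_{i\in\Lambda}(p^i-p^{i-1})$.

\begin{theorem}[\cite{AKHW}, \cite{AK26}]\label{thm:input}
As a bigraded $\F_p$-vector space, the syntomic cohomology modulo
$(p,v_1,\dots,v_{n+1})$ of any $E_1$-$MU$-algebra form of $k(n)$ is
\[
E(\partial,\bar\epsilon_1,\dots,\bar\epsilon_n,\lambda_{n+1})\oplus
\bigoplus_{\Lambda}\F_p\{t^d\bar\epsilon_\Lambda\lambda_{n+1}\mid
0<d-f(\Lambda)\le p^{n+1}-p^n\}\,.
\]
That of any $E_1$-$MU$-algebra form of $\BP{n}$ is
\[
E(\partial,\lambda_1,\dots,\lambda_{n+1})\oplus
\bigoplus_{j=1}^{n+1}E(\lambda_i\mid1\le i\le n+1,\ i\ne j)\otimes
\F_p\{t^{dp^{j-1}}\lambda_j\mid0<d<p\}\,.
\]
\end{theorem}

\begin{theorem}\label{thm:tc}
Let $p$ be odd, and let $B$ be an $E_1$-$MU$-algebra form of $k(n)$ or $\BP{n}$.
Then $TC(B)_p$ has a resolution in which $F^s$ is a wedge of one copy of
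$\Sigma^q\BP{n+1}_p$ for each basis element of bidegree $(s,q)$ in
Theorem~\ref{thm:input}. For $k(n)$ the range is $-n\le s\le2$. For $\BP{n}$ it
is $0\le s\le n+2$, and $F^0=\BP{n+1}_p$.
\end{theorem}

\begin{proof}
The syntomic cohomology is finite, so $\fil TC(B)$ is admissible by
Lemma~\ref{lem:adm}. In the case of $k(n)$ each exponent satisfies
$0<d<p^{n+1}$, so $t^d\lambda_{n+1}$ has positive internal degree. In the case
of $\BP{n}$ the same holds for $t^{dp^{j-1}}\lambda_j$. In both cases all
internal degrees lie between $0$ and $\sum_{i=1}^{n+1}2p^i$. By~\eqref{eq:c} the
syntomic cohomology is narrow, and Theorem~\ref{thm:res} applies. The ranges
of $s$ are read off from the bases.
\end{proof}

Counting the basis elements gives the numbers in Theorem~\ref{thm:main}(a)
and~(b). The case $B=k(1)$ gives~\eqref{eq:example}.

\begin{remark}
In weight $i$, the filtration of Theorem~\ref{thm:res} identifies
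$\Sigma^{-2i}\gr^i\fil TC(B)$ with the cochain complex $\pi_{2i}F^\bullet$ of
finitely generated free $\Z_p$-modules. So the resolution computes the integral
syntomic cohomology of $B$, and its spectral sequence has the same $E_2$-term as
the motivic spectral sequence.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:unit}]
For $B=\BP{n}$, the group $T^{0,*}$ is generated by the image of
$1\in\pi_0\fil^0TC(B)$. By the last assertion of Theorem~\ref{thm:res}, the map
$TC(B)_p\to F^0=\BP{n+1}_p$ takes $1$ to an element of $\Z_p$ that is nonzero
modulo $p$. We divide by this unit and precompose with the cyclotomic trace.

For the second claim, $ku_p$ is a wedge of the $\ell_p$-modules
$\Sigma^{2i}\ell_p$ for $0\le i\le p-2$. The composite of $K(ku)\to K(ku_p)$
with the transfer to $K(\ell_p)$ therefore takes $1$ to the $p$-adic unit $p-1$.
We continue by the trace to $TC(\ell_p)_p\simeq TC(\ell)_p$ and by the map just
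constructed, and divide by $p-1$.
\end{proof}

\begin{theorem}\label{thm:k}
Let $p$ be odd. For any $E_1$-$MU$-algebra forms of $k(n)$ and $\BP{n}$, the
spectra $K(k(n))_p$, $K(K(n))_p$ and $K(\BP{n}_p)_p$ are finite
$\BP{n+1}_p$-complexes.
\end{theorem}

\begin{proof}
For $B=k(n)$ or $\BP{n}$, the ring $\pi_0(B_p)$ is $\F_p$ or $\Z_p$.
By~\cite{DGM13} and \cite{HM97}, the cyclotomic trace sits in a cofiber sequence
\[
K(B_p)_p\to TC(B)_p\to\Sigma^{-1}H\Z_p\,.
\]
The localization theorem of~\cite{BM08}, in the general form
of~\cite{BL14}, gives a cofiber sequence
\[
K(\F_p)_p\to K(k(n))_p\to K(K(n))_p\,,
\]
and $K(\F_p)_p\simeq H\Z_p$ by~\cite{Qu72}. The spectrum $H\Z_p$ is a finite
$\BP{n+1}_p$-complex, and so is $TC(B)_p$ by Theorem~\ref{thm:tc}.
\end{proof}

\begin{thebibliography}{AKHW}

\bibitem[AK26]{AK26} G.~Angelini-Knoll, \emph{Syntomic cohomology of truncated
Brown--Peterson spectra}, arXiv:2602.14380.

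\bibitem[AKB26]{AKB26} G.~Angelini-Knoll and H.~\"O.~Bay\i nd\i r, \emph{On the
integral algebraic $K$-theory of Morava $K$-theory}, arXiv:2607.21567.

\bibitem[AKHW]{AKHW} G.~Angelini-Knoll, J.~Hahn and D.~Wilson, \emph{Syntomic
cohomology of Morava $K$-theory}, arXiv:2410.07048.

\bibitem[AL17]{AL17} V.~Angeltveit and J.~A.~Lind, \emph{Uniqueness of
$BP\langle n\rangle$}, J. Homotopy Relat. Struct. \textbf{12} (2017), 17--30.

\bibitem[AR02]{AR02} Ch.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of
topological $K$-theory}, Acta Math. \textbf{188} (2002), 1--39.

\bibitem[AR12]{AR12} Ch.~Ausoni and J.~Rognes, \emph{Algebraic $K$-theory of the
first Morava $K$-theory}, J. Eur. Math. Soc. \textbf{14} (2012), 1041--1079.

\bibitem[BL14]{BL14} C.~Barwick and T.~Lawson, \emph{Regularity of structured
ring spectra and localization in $K$-theory}, arXiv:1402.6038.

\bibitem[BM08]{BM08} A.~J.~Blumberg and M.~A.~Mandell, \emph{The localization
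sequence for the algebraic $K$-theory of topological $K$-theory}, Acta Math.
\textbf{200} (2008), 155--179.

\bibitem[BM94]{BM94} M.~B\"okstedt and I.~Madsen, \emph{Topological cyclic
homology of the integers}, Ast\'erisque \textbf{226} (1994), 57--143.

\bibitem[BSY]{BSY} R.~Burklund, T.~M.~Schlank and A.~Yuan, \emph{The chromatic
Nullstellensatz}, arXiv:2207.09929.

\bibitem[DGM13]{DGM13} B.~I.~Dundas, T.~G.~Goodwillie and R.~McCarthy, \emph{The
local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem[GIKR]{GIKR} B.~Gheorghe, D.~C.~Isaksen, A.~Krause and N.~Ricka,
\emph{$\mathbb C$-motivic modular forms}, J. Eur. Math. Soc. \textbf{24} (2022),
3597--3628.

\bibitem[GWX]{GWX} B.~Gheorghe, G.~Wang and Z.~Xu, \emph{The special fiber of
the motivic deformation of the stable homotopy category is algebraic}, Acta
Math. \textbf{226} (2021), 319--407.

\bibitem[HRW]{HRW} J.~Hahn, A.~Raksit and D.~Wilson, \emph{A motivic filtration
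on the topological cyclic homology of commutative ring spectra},
arXiv:2206.11208.

\bibitem[HW22]{HW22} J.~Hahn and D.~Wilson, \emph{Redshift and multiplication
for truncated Brown--Peterson spectra}, Ann. of Math. \textbf{196} (2022),
1277--1351.

\bibitem[HM97]{HM97} L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of
finite algebras over Witt vectors of perfect fields}, Topology \textbf{36}
(1997), 29--101.

\bibitem[Lee24]{Lee24} D.~J.~Lee, \emph{Uniqueness of $p$-local truncated
Brown--Peterson spectra}, preprint, 2024.

\bibitem[LL24]{LL24} D.~J.~Lee and I.~Levy, \emph{On the Hahn--Wilson
conjecture}, preprint, 2024.

\bibitem[MR99]{MR99} M.~Mahowald and C.~Rezk, \emph{Brown--Comenetz duality and
the Adams spectral sequence}, Amer. J. Math. \textbf{121} (1999), 1153--1177.

\bibitem[Mi58]{Mi58} J.~Milnor, \emph{The Steenrod algebra and its dual}, Ann.
of Math. \textbf{67} (1958), 150--171.

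\bibitem[NS18]{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic
homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Counterexamples to the Hahn--Wilson
conjecture at height two}, preprint, 2026, github.com/openai/math.

\bibitem[Ps23]{Ps23} P.~Pstr\c agowski, \emph{Synthetic spectra and the cellular
motivic category}, Invent. Math. \textbf{232} (2023), 553--681.

\bibitem[Qu72]{Qu72} D.~Quillen, \emph{On the cohomology and $K$-theory of the
general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972),
552--586.

\end{thebibliography}
\end{document}
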